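\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\def\CC{{\mathbb C}}
\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\def\ZZ{{\mathbb Z}}
\def\D{{\mathcal D}}
\def\O{{\mathcal O}}
\def\HMF{{\rm HMF}}
\def\Hom{{\rm Hom}}
\def\Jac{{\rm Jac}}
\def\HH{{\rm HH}}
\def\GL{{\rm GL}}
\def\Ku{{\rm Ku}}
\def\id{{\rm id}}
\def\prim{{\rm prim}}

\begin{document}
\title[A Torelli theorem for graded matrix factorizations]{A global Torelli theorem for graded matrix factorizations of Calabi--Yau type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
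The category of graded matrix factorizations of a non-degenerate form of degree $d$ in $n$ variables is Calabi--Yau when $d$ divides $n$. Its Serre functor is then a translation, and the known reconstructions of the form need the grading shift as additional data.

We prove that for all but finitely many pairs $(d,n)$ with $3\le d\le n$, including $(5,5)$, the dg category alone determines every non-degenerate form. We show that an equivalence between two such categories extends to an algebraic family which dominates the space of forms on both sides. The generic Torelli theorems of Hodge theory therefore imply a categorical statement with no genericity assumption.

In particular, two smooth quintic threefolds with equivalent derived categories are isomorphic, and an autoequivalence of a smooth quintic acts on the third cohomology, up to sign, as an automorphism of the quintic.
\end{abstract}
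\maketitle

\section{Introduction}

Let $f\in S:=\CC[x_1,\dots,x_n]$ be a form of degree $d$, $3\le d\le n$, whose zero locus $X_f\subset\PP^{n-1}$ is smooth. By a theorem of Orlov \cite{Or2}, the category $\HMF^\ZZ_S(f)$ of graded matrix factorizations is equivalent to $\D^b(X_f)$ if $d=n$, and to the Kuznetsov component $\Ku(X_f)\subset\D^b(X_f)$ if $d<n$.

Graded matrix factorizations are the algebraic side of homological mirror symmetry for singularities. For a polynomial of chain type with its maximal grading, Aramaki--Takahashi \cite{ArT} generate the category by one orbit of a grading shift, which is a root of the Serre functor up to translation, and identify its Grothendieck group with a Milnor lattice. In that setting the polynomial has no moduli. With the standard grading it does, and the basic question about the invariant is whether it is complete.

\begin{prob}[cf.\ \cite{HR,Pi}]\label{prob}
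Does $\HMF^\ZZ_S(f)$ determine $f$ up to a linear change of variables?
\end{prob}

For cubic threefolds the answer is affirmative by \cite{BMMS}. Huybrechts--Rennemo \cite{HR} and Pirozhkov \cite{Pi} recover Fano hypersurfaces from the category \emph{together with} the grading shift $(1)$. Lin--Zhang \cite{LZ} and Lin--Rennemo--Zhang \cite{LRZ} use the Serre functor in place of $(1)$ and settle most cases in which $d$ does not divide $n$.

When $d$ divides $n$, the Serre functor is a power of the translation functor. Neither this method nor the theorem of Bondal--Orlov \cite{BO} then applies. This case contains all Calabi--Yau hypersurfaces. It also contains quartic surfaces and cubic fourfolds, for which the answer is negative \cite{Og,Pe}.

\begin{rem}
Hodge theory gives information about \emph{very general} forms, by the generic Torelli theorems of Donagi \cite{Do}, Cox--Green \cite{CG} and Voisin \cite{V1,V2}. These do not apply to a prescribed form, such as the quintic of chain type $x_1^4x_2+x_2^4x_3+x_3^4x_4+x_4^4x_5+x_5^5$. To our knowledge, no global Hodge theoretic Torelli theorem is available even for quintic threefolds.
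\end{rem}

Our aim is to answer Problem~\ref{prob} for every form, including the Calabi--Yau case. The main theorem (Theorem~\ref{thm:main}) has the following consequence.

\begin{thm}\label{thm:intro}
There is a finite set of pairs, not containing $(5,5)$, such that the following holds for every $(d,n)$ with $3\le d\le n$ outside this set. If $f,g$ are forms of degree $d$ in $n$ variables defining smooth hypersurfaces and
\begin{equation}
\HMF^\ZZ_S(f)\cong\HMF^\ZZ_S(g)
\end{equation}
as $\CC$-linear dg categories, then $g=f\circ\alpha$ for some $\alpha\in\GL_n(\CC)$.

In particular, derived equivalent smooth quintic threefolds are isomorphic.
\end{thm}

The generic Torelli theorems are used as an input. What we add is the passage from very general forms to all forms. An equivalence is given by a matrix factorization of $g(y)-f(x)$. When $f$ is deformed, the obstruction to deforming this factorization is multiplication by a form of degree $d$ in $y$, so it can be absorbed into $g$. One pair of inequivalent forms with equivalent categories would therefore give a family of such forms large enough to contradict the generic Torelli theorem. The idea of deforming a Fourier--Mukai kernel along matching Hochschild classes is taken from Toda \cite{Tod}, Huybrechts--Macr\`\i--Stellari \cite{HMS} and Addington--Thomas \cite{AdT}. For graded matrix factorizations it becomes a finite system of polynomial equations, so the resulting family is automatically algebraic.

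The paper is organized as follows. Section~2 collects the results on hypersurfaces and matrix factorizations which we use. In Section~3 we compute the obstruction space of an invertible kernel, state the deformation theorem and the main theorem, and derive the corollaries. Both theorems are proved in Section~4.

Three questions are not settled here. The finite set in Theorem~\ref{thm:intro} is inherited from \cite{V2}, and we do not determine it. For $d<n$ we treat only equivalences which lift to dg categories. Finally, we do not exclude Fourier--Mukai partners of a quintic which are not hypersurfaces.

\section{Preliminaries}

All categories and functors are $\CC$-linear. We fix integers $3\le d\le n$ with $n\ge4$, and put $m:=n-2$.

\subsection{Homogeneous polynomials}

A form $f\in S_d$ is \emph{non-degenerate} if $X_f$ is smooth. Such forms make up an affine open subset $U\subset S_d$. We write
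\[
\Jac(f):=S/(\partial_1f,\dots,\partial_nf).
\]

\begin{prop}[{\cite[Chapters~0, 1 and 4]{MFK}}]\label{prop:git}
The action of $\GL_n(\CC)$ on $U$ is proper and has finite stabilizers. The fibers of the morphism from $U$ to the affine variety $M:={\rm Spec}\,\CC[U]^{\GL_n}$ are the orbits. \qed
\end{prop}

Let $h$ be the hyperplane class of $X=X_f$. The primitive cohomology $H^m_\prim(X,\QQ)$ is the orthogonal complement of $\QQ[h]$ in $H^*(X,\QQ)$, and it is annihilated by $h$. Its integral classes form a non-degenerate lattice $H^m_\prim(X,\ZZ)$. Since $U$ is connected, the isometry class of this lattice does not depend on $f$.

A subset of a complex variety is \emph{meagre} if it is a countable union of subsets which are nowhere dense in the classical topology.

\begin{prop}[Noether--Lefschetz, see \cite{De}]\label{prop:NL}
Suppose that $(d,n)\ne(3,4)$. For $f$ outside a meagre subset of $U$, every algebraic class in $H^*(X_f,\QQ)$ belongs to $\QQ[h]$. \qed
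\end{prop}

We need only a weak form of the generic Torelli theorem.

\begin{defn}\label{def:GT}
The pair $(d,n)$ has the \emph{generic Torelli property} if there is a meagre subset $\Sigma\subset U$ such that any $f,g\in U\setminus\Sigma$ admitting a Hodge isometry
\[
H^m_\prim(X_f,\ZZ)\cong H^m_\prim(X_g,\ZZ)
\]
lie in the same $\GL_n(\CC)$-orbit.
\end{defn}

This property fails for $(3,4)$, since cubic surfaces have moduli and constant periods.

\begin{thm}\label{thm:GT}
The generic Torelli property holds in the following cases.
\begin{enumerate}
\item $d\nmid n$, except for $(3,4)$ and possibly for $d=4$, $n\equiv2\pmod 4$ {\rm(Donagi \cite{Do}, Cox--Green \cite{CG})}.
\item $(d,n)=(5,5)$ {\rm(Voisin \cite{V1})}.
\item All but finitely many of the remaining pairs, in particular $d\mid n$ with $d$ sufficiently large {\rm(Voisin \cite{V2})}. \qed
\end{enumerate}
\end{thm}

\subsection{Matrix factorizations}

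Let $P$ be a polynomial ring graded by an abelian group $L$, and let $W\in P$ have degree $\vec w$. An $L$-graded matrix factorization $E$ of $W$ consists of graded free modules $E_0,E_1$ of finite rank and maps $E_0\to E_1\to E_0(\vec w)$. We regard these maps as one odd operator $D$ on $E_0\oplus E_1$, subject to $D^2=W\cdot\id$. The translation functor $T$ satisfies $T^2=(\vec w)$.

Let $\Hom^p(E,E')$ be the space of pairs of degree preserving maps from the components of $E$ to those of $T^pE'$. The graded commutator with $D$ makes $\Hom^\bullet(E,E')$ a complex. This defines a dg category whose homotopy category is $\HMF^L_P(W)$. By a \emph{dg functor} we mean a quasi-functor between these enhancements. For $a\in P_{\vec w}$, the element $a\cdot\id_E$ is a cocycle in $\Hom^2(E,E)$.

Let $\CC^{stab}$ be the stabilization of $S/(x_1,\dots,x_n)$. Its underlying module is $S\otimes\bigwedge(\theta_1,\dots,\theta_n)$, and its operator is
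\begin{equation}\label{eq:stab}
\sum_ix_i\frac{\partial}{\partial\theta_i}+\frac1d\sum_i(\partial_if)\,\theta_i .
\end{equation}

\begin{prop}[cf.\ \cite{Dy,PV,BFK}]\label{prop:basic}
Let $f\in U$. The category $\HMF^\ZZ_S(f)$ is smooth, proper and idempotent complete. It is split-generated by
\[
G:=\bigoplus_{i=0}^{d-1}\CC^{stab}(i),
\]
and its Serre functor is $T^n\circ(-n)$. \qed
\end{prop}

Put $\hat c:=n-2n/d$. If $d\mid n$, then the Serre functor is $T^{\hat c}$.

\begin{thm}[Orlov \cite{Or2}; see {\cite[Section~6]{BFK}} for enhancements]\label{thm:orlov}
For $f\in U$, the category $\HMF^\ZZ_S(f)$ is dg equivalent to
\[
\Ku(X_f):=\langle\O,\O(1),\dots,\O(n-d-1)\rangle^\perp\subset\D^b(X_f),
\]
compatibly with linear changes of variables. \qed
\end{thm}

Let $S':=\CC[y_1,\dots,y_n]$, and let $f\in S_d$ and $g\in S'_d$ be non-degenerate. Grade $S\otimes S'$ by
\begin{equation}
L:=(\ZZ\vec x\oplus\ZZ\vec y)/(d\vec x-d\vec y),\qquad \deg x_i=\vec x,\quad\deg y_i=\vec y .
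\end{equation}

\begin{defn}
A \emph{kernel from $f$ to $g$} is an $L$-graded matrix factorization $K$ of $g(y)-f(x)$. For $E\in\HMF^\ZZ_S(f)$, graded by $\ZZ\vec x$, set
\[
\Phi_K(E):=\bigoplus_{j\in\ZZ}(K\otimes_SE)_{j\vec y}.
\]
This is a graded factorization of $g$, homotopy equivalent to one of finite rank. We call $K$ \emph{invertible} if $\Phi_K$ is an equivalence.
\end{defn}

For $\zeta\in\mu_d$, let $\Delta_\zeta$ be the $\ZZ$-graded factorization of $f(y)-f(x)$ obtained by stabilizing $(S\otimes S')/(y_1-\zeta x_1,\dots,y_n-\zeta x_n)$. Let $\Delta_f$ be the $L$-graded factorization induced from $\Delta_1$. Its underlying $\ZZ$-graded factorization is $\bigoplus_\zeta\Delta_\zeta$.

\begin{thm}[{\cite[Section~5]{BFK}, \cite[Section~2]{PV}}]\label{thm:kernel}
The assignment $K\mapsto\Phi_K$ identifies the category of kernels from $f$ to $g$ with the category of dg functors $\HMF^\ZZ_S(f)\to\HMF^\ZZ_{S'}(g)$. Composition corresponds to convolution of kernels, and the identity corresponds to $\Delta_f$. \qed
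\end{thm}

Thus the Hochschild cohomology of $\HMF^\ZZ_S(f)$ is
\[
\HH^p(f):=H^p\Hom^\bullet(\Delta_f,\Delta_f).
\]
The following computation is a special case of \cite[Section~5]{BFK}.

\begin{prop}\label{prop:HH}
The maps $a\mapsto a(x)\cdot\id$ and $a\mapsto a(y)\cdot\id$ induce the same injection $\Jac(f)_{kd}\to\HH^{2k}(f)$. These injections exhaust $\HH^*(f)$ if $d\nmid n$. If $d\mid n$, their cokernel is $(d-1)$-dimensional and lies in degree $\hat c$. In particular,
\begin{equation}\label{eq:HH2}
\HH^2(f)=\Jac(f)_d\qquad\text{if }(d,n)\ne(4,4),\ (3,6).
\end{equation}
\end{prop}

\begin{proof}
By adjunction, $\HH^p(f)=\bigoplus_\zeta H^p\Hom^\bullet(\Delta_1,\Delta_\zeta)$. The summand indexed by $\zeta$ is computed by restricting the dual of $\Delta_1$ to $y=\zeta x$.

For $\zeta=1$, this restriction is the Koszul complex of $\partial_1f,\dots,\partial_nf$. It contributes $\Jac(f)_{kd}$ to $\HH^{2k}(f)$, and $x$ and $y$ act on it in the same way.

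For $\zeta\ne1$, the restriction is a perturbation of the dual Koszul complex of $(\zeta-1)x_1,\dots,(\zeta-1)x_n$. Its total cohomology is one-dimensional, spanned by a morphism $\Delta_1\to T^n\Delta_\zeta(-n)$. It therefore contributes only if $d\mid n$, and then in degree $\hat c$.

The only solutions of $d\mid n$ and $\hat c=2$ are $(4,4)$ and $(3,6)$.
\end{proof}

\section{Main result}

For the rest of the paper we assume that
\begin{equation}\label{eq:ass}
(d,n)\ne(4,4),\ (3,6).
\end{equation}
Let $K$ be an invertible kernel from $f$ to $g$, with operator $D$.

\begin{prop}\label{prop:obs}
The maps $a\mapsto a(x)\cdot\id_K$ and $b\mapsto b(y)\cdot\id_K$ give isomorphisms
\begin{equation}\label{eq:two}
\Jac(f)_d\xrightarrow{\ \sim\ }H^2\Hom^\bullet(K,K)\xleftarrow{\ \sim\ }\Jac(g)_d .
\end{equation}
\end{prop}

\begin{proof}
Precomposition with $\Phi_K$ is an equivalence from the category of kernels from $g$ to $g$ to the category of kernels from $f$ to $g$. It takes $\Delta_g$ to $K$. Being a convolution, it commutes with multiplication by polynomials in the target variables. Hence the second map is an isomorphism by \eqref{eq:HH2}. For the first map, use postcomposition with $\Phi_K$, which takes $\Delta_f$ to $K$.
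\end{proof}

Denote by $\vartheta_K:\Jac(f)_d\to\Jac(g)_d$ the isomorphism given by \eqref{eq:two}. It is the map induced by $\Phi_K$ on $\HH^2$.

We now fix the graded free module underlying $K$ and vary everything else. Define
\begin{equation}
\mathcal Z:=\bigl\{(f',g',D')\in S_d\times S'_d\times\Hom^1(K,K)\ \big|\ D'^2=(g'(y)-f'(x))\cdot\id\bigr\}.
\end{equation}
The three vector spaces are finite dimensional, so $\mathcal Z$ is an affine scheme of finite type. A closed point $z$ of $\mathcal Z$ consists of forms $f_z,g_z$ and a factorization $K_z$ of $g_z(y)-f_z(x)$. Put $z_0:=(f,g,D)$.

\begin{thm}\label{thm:def}
The point $z_0$ has a smooth irreducible open neighborhood $Z\subset\mathcal Z$ with the following properties.
\begin{enumerate}
\item Both $z\mapsto f_z$ and $z\mapsto g_z$ are smooth morphisms $Z\to U$.
\item The functor $\Phi_{K_z}$ is fully faithful for every closed point $z\in Z$.
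\end{enumerate}
\end{thm}

Our main theorem follows by combining Theorem~\ref{thm:def} with Hodge theory.

\begin{thm}\label{thm:main}
Suppose that $(d,n)$ satisfies \eqref{eq:ass} and has the generic Torelli property. Let $f,g\in U$ be arbitrary, and let
\[
\Phi:\HMF^\ZZ_S(f)\longrightarrow\HMF^\ZZ_S(g)
\]
be a dg equivalence. Then there exists $\alpha\in\GL_n(\CC)$ such that $g=f\circ\alpha$. Moreover, $\alpha$ can be chosen so that the map $\Jac(f)_d\to\Jac(g)_d$ induced by $\Phi$ on $\HH^2$ is $a\mapsto a\circ\alpha$.
\end{thm}

\begin{rem}
Assumption \eqref{eq:ass} cannot be dropped. Quartic surfaces and cubic fourfolds have the generic Torelli property, but they are not determined up to projective equivalence by their categories \cite{Og,Pe}. In these two cases $\HH^2$ contains the classes with $\zeta\ne1$, which cannot be absorbed into $g$.
\end{rem}

The first assertion of Theorem~\ref{thm:intro} follows from Theorems~\ref{thm:GT} and~\ref{thm:main}. In geometric terms we obtain the following.

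\begin{cor}\label{cor:geom}
Let $(d,n)$ be as in Theorem~\ref{thm:main}, and let $X,Y\subset\PP^{n-1}$ be smooth hypersurfaces of degree $d$.
\begin{enumerate}
\item If $d=n$ and $\D^b(X)\cong\D^b(Y)$ as triangulated categories, then $X$ and $Y$ are projectively equivalent. This applies to quintic threefolds, and to Calabi--Yau hypersurfaces of every sufficiently large dimension.
\item If $d<n$ and there is an equivalence $\Ku(X)\cong\Ku(Y)$ of Fourier--Mukai type, then $X$ and $Y$ are projectively equivalent.
\end{enumerate}
\end{cor}

\begin{proof}
The equivalence in (1) is of Fourier--Mukai type by \cite{Or1}. Functors of Fourier--Mukai type lift to dg functors, so Theorems~\ref{thm:orlov} and~\ref{thm:main} apply.
\end{proof}

The last assertion of Theorem~\ref{thm:main} also restricts autoequivalences.

\begin{cor}\label{cor:aut}
Let $X$ be a smooth quintic threefold. The image of ${\rm Aut}\,\D^b(X)$ in $\GL(H^3(X,\QQ))$ is $\{\pm\sigma^*\mid\sigma\in{\rm Aut}(X)\}$.
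\end{cor}

\begin{proof}
The translation functor acts as $-1$, which gives one inclusion.

Conversely, let $\Phi$ be an autoequivalence. By Theorem~\ref{thm:main}, after composing with an automorphism of $X$ we may assume that $\Phi$ acts trivially on $\HH^2$. Since $\hat c=3$, Proposition~\ref{prop:HH} shows that the ring $\HH^{\rm even}$ is generated by $\HH^2$. So $\Phi$ acts trivially on this ring.

As $\omega_X$ is trivial, the odd Hochschild homology of $X$ is a free $\HH^{\rm even}$-module generated by its one-dimensional piece of extreme degree. Hence $\Phi$ acts on it by a scalar. By \cite{MS}, this action is identified with the action of $\Phi$ on $H^3(X,\CC)$. The latter preserves the intersection form, so the scalar is $\pm1$.
\end{proof}

\section{Proof}

Theorem~\ref{thm:def} is proved in Sections~4.1 and~4.2, and Theorem~\ref{thm:main} in Sections~4.3 and~4.4.

\subsection{Deforming the kernel}

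\begin{lem}\label{lem:smooth}
The projections $\mathcal Z\to S_d$ and $\mathcal Z\to S'_d$ are smooth at $z_0$.
\end{lem}

\begin{proof}
We verify the infinitesimal criterion for the first projection. Let $A'\to A$ be a surjection of Artinian local $\CC$-algebras with residue field $\CC$, whose kernel $\CC\varepsilon$ is annihilated by the maximal ideal. Let $(f_A,g_A,D_A)\in\mathcal Z(A)$ lift $z_0$, and let $\tilde f\in S_d\otimes A'$ lift $f_A$.

Choose arbitrary lifts $\tilde g$ and $\tilde D$ of $g_A$ and $D_A$. Then
\begin{equation}\label{eq:o}
\tilde D^2-(\tilde g(y)-\tilde f(x))\cdot\id=\varepsilon\,o
\end{equation}
for some $o\in\Hom^2(K,K)$. The left hand side commutes with $\tilde D$, so $o$ is a cocycle. By Proposition~\ref{prop:obs}, there are $u\in\Hom^1(K,K)$ and $b\in S'_d$ such that
\[
o=Du+uD+b(y)\cdot\id .
\]
Therefore
\[
(\tilde D-\varepsilon u)^2=\tilde D^2-\varepsilon(Du+uD)=\bigl((\tilde g+\varepsilon b)(y)-\tilde f(x)\bigr)\cdot\id .
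\]
Thus $(\tilde f,\tilde g+\varepsilon b,\tilde D-\varepsilon u)$ is the required point of $\mathcal Z(A')$.

The same argument, with the other isomorphism in \eqref{eq:two}, treats the second projection.
\end{proof}

In particular, $\mathcal Z$ is smooth at $z_0$. Since smoothness is an open condition, $z_0$ has a smooth irreducible affine neighborhood $Z={\rm Spec}\,R$ satisfying Theorem~\ref{thm:def}~(1).

\subsection{Full faithfulness}

Let $K_R$ be the universal factorization of $g_R(y)-f_R(x)$ over $R$. Formula \eqref{eq:stab} defines a factorization $G_R$ of $f_R$ over $R[x]$. Its fiber $G_z$ is the split generator of Proposition~\ref{prop:basic}.

\begin{lem}\label{lem:finite}
As a graded factorization of $g_R$ over $R[y]$, the object $\Phi_{K_R}(G_R)$ is the direct sum of a contractible factorization and a factorization $H_R$ which is free of finite rank.
\end{lem}

\begin{proof}
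Write $N:=\Phi_{K_R}(G_R)$, and let $\partial$ be its operator. We have $\partial=\delta+\delta'$, where $\delta=\sum x_i\,\partial/\partial\theta_i$ lowers the exterior degree by one and $\delta'$ does not lower it.

Choose a homogeneous basis of $K_R$ and a homogeneous $\CC$-linear splitting of the Koszul resolution of $\CC$ over $S$. They give a decomposition of graded $R[y]$-modules
\[
N=A\oplus B\oplus C
\]
which is compatible with the exterior degree. Here $A$ is free of finite rank, and $\delta$ maps $B$ isomorphically onto $C$.

The component $B\to C$ of $\partial$ has the form $\delta\circ(1+\nu)$, where $\nu$ raises the exterior degree. Hence $\nu$ is nilpotent and this component is an isomorphism. It follows that $\partial$ is injective on $B$ and that $N=A\oplus B\oplus\partial B$.

Define an odd operator $s$ by $s|_{A\oplus B}=0$ and $s(\partial b)=b$ for $b\in B$. Put $e:=\partial s+s\partial$. As $\partial^2=g_R\cdot\id$, the operator $e$ commutes with $\partial$, takes values in $B\oplus\partial B$, and is the identity there. So $e$ is a null-homotopic idempotent. Its image is contractible, and $H_R:=\ker e$ is isomorphic to $A$ as a module.
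\end{proof}

This decomposition is compatible with base change. The functor $\Phi_{K_R}$, followed by projection to $H_R$, gives a chain map
\[
\varphi:\Hom^\bullet(G_R,G_R)\longrightarrow\Hom^\bullet(H_R,H_R).
\]
Each term of these two complexes is a free $R$-module of finite rank. Since $G_z$ is a split generator, $\Phi_{K_z}$ is fully faithful if and only if the fiber $\varphi_z$ is a quasi-isomorphism.

\begin{lem}\label{lem:open}
The closed points $z$ for which $\varphi_z$ is a quasi-isomorphism form a Zariski open subset of $Z$.
\end{lem}

\begin{proof}
For $\ZZ$-graded factorizations $E,E'$ of finite rank, the space $\Hom^p(E,E')$ vanishes for $p\ll0$, because the matrix entries would have negative degree. The bound depends only on the underlying graded modules.

By Serre duality, $H^p\Hom^\bullet(E,E)$ is dual to $H^{n-p}\Hom^\bullet(E,E(-n))$. It therefore vanishes for $p\gg0$, again with a bound depending only on the graded modules.

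Thus the cohomology of the cone of $\varphi_z$ is concentrated in a finite range of degrees which does not depend on $z$. In each of these degrees, its vanishing is an open condition by semicontinuity of the rank of a matrix.
\end{proof}

This open set contains $z_0$. Replacing $Z$ by it, we obtain Theorem~\ref{thm:def}.

\subsection{Hodge isometries}

Let $X=X_f$ with $f\in U$. Denote by $\Lambda(X)\subset H^*(X,\QQ)$ the image of the topological K-group $K^0(X)\oplus K^1(X)$ under $v\mapsto{\rm ch}(v)\sqrt{{\rm td}_X}$.

A Fourier--Mukai functor $\Psi:\D^b(X)\to\D^b(Y)$ induces a map $\Psi^H$ on rational cohomology, given by an algebraic correspondence. We use two standard properties; see \cite[Section~2]{AdT} and \cite{Ca}. First, $\Psi^H$ takes $\Lambda(X)$ into $\Lambda(Y)$. Second, adjoint functors induce adjoint maps for the Mukai pairing $\langle\ ,\ \rangle$.

The classes ${\rm td}_X$ and $c_1(X)$ are polynomials in $h$. Hence $H^m_\prim(X,\QQ)$ is both the left and the right orthogonal of $\QQ[h]$ for the Mukai pairing. On $H^m_\prim(X,\QQ)$, this pairing is the intersection form multiplied by a non-zero constant depending only on $m$.

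\begin{lem}\label{lem:lattice}
We have $\Lambda(X)\cap H^m_\prim(X,\QQ)=H^m_\prim(X,\ZZ)$.
\end{lem}

\begin{proof}
Multiplication by $\sqrt{{\rm td}_X}$ fixes primitive classes, so we may work with ${\rm ch}$. The integral cohomology groups of $X$ and of $\PP^{n-1}$ are torsion free. On either space, therefore, the lowest non-zero component of a Chern character is integral, and every homogeneous integral class occurs in this way \cite{AH}. This proves the inclusion $\subset$.

Let $\gamma\in H^m_\prim(X,\ZZ)$, and choose $v$ with ${\rm ch}(v)=\gamma+(\text{terms of degree}>m)$. Suppose that there is a non-zero higher term, and let $\beta\in H^j(X,\QQ)$ be the lowest one.

Let $\iota:X\to\PP^{n-1}$ be the inclusion. We have $h\gamma=0$ and $\iota_*\gamma=0$. By the Riemann--Roch theorem, the lowest component of ${\rm ch}(\iota_*v)$ is $\iota_*\beta$, which is thus integral. For $j>m$, the map
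\[
\iota_*:H^j(X,\ZZ)\to H^{j+2}(\PP^{n-1},\ZZ)
\]
is an isomorphism by the Lefschetz theorem. So $\beta$ is integral, and we can subtract from $v$ a class whose Chern character begins with $\beta$. After finitely many steps we reach ${\rm ch}(v)=\gamma$.
\end{proof}

\begin{lem}\label{lem:hodge}
Let $X,Y\subset\PP^{n-1}$ be smooth hypersurfaces of degree $d$. Suppose that all algebraic classes on $X$ lie in $\QQ[h]$, and that there is a fully faithful dg functor $\Ku(X)\to\Ku(Y)$. Then there is a Hodge isometry $H^m_\prim(X,\ZZ)\cong H^m_\prim(Y,\ZZ)$.
\end{lem}

\begin{proof}
Let $\Psi$ be the composite
\[
\D^b(X)\longrightarrow\Ku(X)\longrightarrow\Ku(Y)\longrightarrow\D^b(Y),
\]
where the first arrow is left adjoint to the inclusion. It is a dg functor, so it is of Fourier--Mukai type \cite{Toe}. The same then holds for its right adjoint $\Psi^!$.

By full faithfulness, $\Psi^!\Psi$ is the projection onto $\Ku(X)$. The cone of the unit $\id\to\Psi^!\Psi$ therefore takes values in $\langle\O,\dots,\O(n-d-1)\rangle$. Its kernel is thus an iterated extension of external products $F\boxtimes\O(i)$ with $F\in\D^b(X)$. By the assumption on $X$, such a kernel annihilates primitive classes. Hence
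\begin{equation}\label{eq:unit}
(\Psi^!)^H\Psi^H\gamma=\gamma\qquad\text{for }\gamma\in H^m_\prim(X,\QQ).
\end{equation}

For each $j$, the class $(\Psi^!)^Hh^j$ is algebraic, so it lies in $\QQ[h]$. For primitive $\gamma$ this gives
\[
\langle\Psi^H\gamma,h^j\rangle=\langle\gamma,(\Psi^!)^Hh^j\rangle=0,
\]
so $\Psi^H\gamma$ is primitive. By Lemma~\ref{lem:lattice}, $\Psi^H$ restricts to a map
\[
\psi:H^m_\prim(X,\ZZ)\longrightarrow H^m_\prim(Y,\ZZ).
\]
It is induced by the codimension $m$ part of an algebraic class on $X\times Y$, so it is a morphism of Hodge structures. By adjunction and \eqref{eq:unit}, it preserves the intersection form. The two lattices are non-degenerate and have the same rank and discriminant. Therefore $\psi$ is bijective.
\end{proof}

\subsection{Specialization}

We now prove Theorem~\ref{thm:main}. By Theorem~\ref{thm:kernel}, we have $\Phi\cong\Phi_K$ for an invertible kernel $K$. Let $Z$ be as in Theorem~\ref{thm:def}.

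\begin{lem}\label{lem:orbit}
For every closed point $z\in Z$, the forms $f_z$ and $g_z$ lie in the same $\GL_n(\CC)$-orbit.
\end{lem}

\begin{proof}
The generic Torelli property excludes $(d,n)=(3,4)$. Let $\Sigma\subset U$ be the union of the meagre subsets in Definition~\ref{def:GT} and Proposition~\ref{prop:NL}. The two projections $Z\to U$ are smooth, hence open in the classical topology. So the two preimages of $\Sigma$ are meagre. By Baire's theorem, the complement $Z^\circ$ of their union is dense in $Z$.

Let $z\in Z^\circ$. Theorems~\ref{thm:def}~(2) and~\ref{thm:orlov} give a fully faithful dg functor $\Ku(X_{f_z})\to\Ku(X_{g_z})$. By Lemma~\ref{lem:hodge} and the generic Torelli property, $f_z$ and $g_z$ lie in the same orbit.

Thus the two morphisms $Z\to U\to M$ agree on a dense subset. Since $Z$ is reduced and $M$ is separated, they agree everywhere. The claim follows from Proposition~\ref{prop:git}.
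\end{proof}

Taking $z=z_0$ proves the first assertion of Theorem~\ref{thm:main}. The second is the following lemma.

\begin{lem}
There exists $\alpha\in\GL_n(\CC)$ such that $g=f\circ\alpha$ and $\vartheta_K(a)=a\circ\alpha$ for all $a\in\Jac(f)_d$.
\end{lem}

\begin{proof}
Consider
\[
I:=\{(z,\alpha)\in Z\times\GL_n(\CC)\mid g_z=f_z\circ\alpha\}.
\]
The projection $I\to Z$ is finite by Proposition~\ref{prop:git}. It is unramified because stabilizers are reduced in characteristic zero, and it is surjective by Lemma~\ref{lem:orbit}.

Choose an irreducible component $I_0$ of $I$ which dominates $Z$, and give it the reduced structure. Then $I_0\to Z$ is surjective. It is also \'etale, being a dominant unramified morphism from an integral scheme to a normal one. Choose a point $(z_0,\alpha)\in I_0$.

Let $a\in S_d$. By Theorem~\ref{thm:def}~(1), there is a tangent vector $(a,b,u)$ to $Z$ at $z_0$. Differentiating the equation of $\mathcal Z$ gives
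\[
Du+uD=(b(y)-a(x))\cdot\id ,
\]
so $\vartheta_K(a)=b$ in $\Jac(g)_d$.

This tangent vector lifts to $I_0$ at $(z_0,\alpha)$. Differentiating the equation of $I$ gives $b=a\circ\alpha+\xi g$ for a linear vector field $\xi$. Since $\xi g$ vanishes in $\Jac(g)$, we obtain $\vartheta_K(a)=a\circ\alpha$.
\end{proof}

This completes the proof of Theorem~\ref{thm:main}.

\end{document}
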